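# Almost global rapid and finite-time stabilization of the bilinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coron, Gagnon and Morancey proved rapid stabilization of the bilinear Schrödinger equation on an interval after linearization at the ground state. Nguyen extended this to the bilinear equation itself, for data close to the ground state. Under the same hypothesis, we remove the smallness assumption and obtain convergence in finite time. Our feedbacks are stationary and stabilize in $H^3$, at any prescribed exponential rate or in finite time, on an explicit open dense set. For stabilization up to phase, this set consists of all states not orthogonal to the ground state, and it cannot be enlarged.

## 1. Introduction

### 1.1 Setting

Consider $i\partial_t\Psi=-\Psi_{xx}-u(t)\mu(x)\Psi$ on $(0,1)$, with Dirichlet conditions and a real control $u$. Let $\varphi_k=\sqrt2\sin(k\pi x)$. As in [CGM, Ng], we set $\psi=e^{i\pi^2t}\Psi$. The ground state then becomes the equilibrium $\varphi_1$ of
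$$i\partial_t\psi=-\psi_{xx}-\pi^2\psi-u(t)\mu(x)\psi,\qquad \psi(t,0)=\psi(t,1)=0.\tag{1}$$
Our only assumption is Hypothesis 1.1 of [CGM]:
$$\mu\in H^3((0,1);\mathbb R),\qquad b_k:=\langle\mu\varphi_1,\varphi_k\rangle\ \text{ satisfies }\ |b_k|\ge ck^{-3}\quad(k\ge1).\tag{2}$$
It is equivalent to exact controllability of the linearized equation [BL]. Throughout, $c,C>0$ denote constants that depend only on $\mu$.

Write $\psi_k=\langle\psi,\varphi_k\rangle$ and $\omega_k=\pi^2(k^2-1)$. Let $H=H^3_{(0)}$ be the space with norm $\|\psi\|_H^2=\sum k^6|\psi_k|^2$, and let $\mathcal S=\{\psi\in H:\|\psi\|_{L^2}=1\}$. A *solution* of (1) with control $u\in L^2_{\rm loc}$ is a continuous $H$-valued function whose coefficients are absolutely continuous and satisfy
$$\dot\psi_k=-i\omega_k\psi_k+iu\langle\mu\psi,\varphi_k\rangle .$$
Solutions conserve the $L^2$ norm.

### 1.2 Previous results

**Linear equations.** Coron, Gagnon and Morancey [CGM] proved rapid stabilization of the linearization of (1). Hayat and Loko [HL] weakened the conditions for general linear systems. Nguyen [Ng] stabilized the linearization in finite time, using a time-dependent feedback with infinitely many switches. For abstract linear systems, Gagnon, Hayat, Marx, Xiang and Zhang [GHMXZ] obtained a similar switching result, and the cost $e^{C\sqrt\lambda}$ for decay rate $\lambda$ when the operator has order two.

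**Equation (1), small data.** Nguyen [Ng] proved that for every rate, a stationary Gramian feedback stabilizes (1) at that rate in a small $H$-neighbourhood of $\varphi_1$. To my knowledge this is the strongest previous extension of [CGM] to (1).

**Large data.** Beauchard and Mirrahimi [BM] proved almost global *approximate* stabilization for a uniform field. Beauchard and Nersesyan [BN] proved semi-global *weak* $H^2$ convergence to the ground state up to phase, with no rate. Their non-resonance hypothesis fails for (1), since $7^2-1^2=8^2-4^2$.

### 1.3 Results

We treat two problems together. Each has a target $\mathcal T$, an open dense set $\mathcal O\subset\mathcal S$, and a size function $d$ on $\mathcal O$.

**(I) The ground state with its phase,** as in [CGM, Ng]:
$$\mathcal T=\{\varphi_1\},\qquad \mathcal O=\{\psi\in\mathcal S:\psi_1\notin[-1,0]\},\qquad d(\psi)=\frac{\|\psi-\psi_1\varphi_1\|_H}{|\psi_1|}+\Big|\tan\frac{\arg\psi_1}2\Big|.$$

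**(II) The ground state up to phase,** as in [BN]:
$$\mathcal T=\{e^{i\theta}\varphi_1:\theta\in\mathbb R\},\qquad \mathcal O=\{\psi\in\mathcal S:\psi_1\ne0\},\qquad d(\psi)=\frac{\|\psi-\psi_1\varphi_1\|_H}{|\psi_1|}.$$

In both cases $\operatorname{dist}_H(\psi,\mathcal T)\le Cd(\psi)$ on $\mathcal O$, and the two quantities are comparable near $\mathcal T$.

Like those of [CGM, Ng], our feedbacks are unbounded on $H$. They have the form
$$u=F(\psi)=\operatorname{Re}\big[\alpha_0(\psi)\psi_{xxx}(0)+\alpha_1(\psi)\psi_{xxx}(1)+\alpha_2(\psi)\big].\tag{3}$$
Along a solution, the two traces are defined as the $L^2_{\rm loc}(dt)$ limits of the traces of the Fourier partial sums. Section 2 shows that these limits exist for every $\mathcal O$-valued solution. A *closed-loop solution* is an $\mathcal O$-valued solution for which (3) holds at almost every time.

**Theorem 1.** *Assume (2), and consider either problem. For every $\lambda\in[1,\infty]$ there is a stationary feedback $F_\lambda$ of the form (3) with the following properties.*

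*Every $\psi^0\in\mathcal O$ generates a unique closed-loop solution on $[0,\infty)$, which depends continuously on $\psi^0$ on bounded time intervals. Put*
$$d_0=d(\psi^0),\qquad \Theta(d_0)=\frac{\exp\big(C(1+d_0^2)\big)}{\log(2+1/d_0)} .$$

*(i) Stability:* $\ \sup_{t\ge0}d(\psi(t))+\|u\|_{L^2(0,\infty)}\le C\big(d_0+d_0^{3/4}\big)$.

*(ii) Rapid stabilization: if $\lambda<\infty$, then*
$$d(\psi(t))\le e^{C\sqrt\lambda}\,e^{-\lambda(t-\Theta(d_0))_+}\,d_0\qquad(t\ge0).$$

*(iii) Finite-time stabilization: if $\lambda=\infty$, then $\psi(t)\in\mathcal T$ and $u(t)=0$ for $t\ge\Theta(d_0)$.*

*For $\lambda<\infty$, the coefficients $\alpha_j$ are locally Lipschitz on $\mathcal O$ for the $H$ norm. For $\lambda=\infty$, they are locally Lipschitz on $\mathcal O\setminus\mathcal T$ and are set to zero on $\mathcal T$. In problem (II), $F_\lambda(e^{i\theta}\psi)=F_\lambda(\psi)$.*

Part (ii) replaces the small neighbourhood in [Ng] by an open dense set that does not depend on $\lambda$. Part (iii) gives finite-time stabilization of the bilinear equation itself, for large data and with a stationary law. To my knowledge, (iii) was not known even locally. The settling time is $O(1/\log(1/d_0))$ as $d_0\to0$.

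Two features of the theorem are optimal.

**Proposition 2.** *(a) In problem (II), the basin $\mathcal O$ is maximal, even among time-dependent phase-invariant feedbacks. Precisely, let $\mathcal O\subset\mathcal B\subset\mathcal S$ with $\mathcal B$ phase-invariant. Let $\phi_t:\mathcal B\to\mathcal S$ be continuous maps that commute with multiplication by $e^{i\theta}$. If $\operatorname{dist}_H(\phi_t(\psi),\mathcal T)\to0$ as $t\to\infty$, uniformly on compact subsets of $\mathcal B$, then $\mathcal B=\mathcal O$.*

*(b) In either problem, there are initial states with arbitrarily small $d_0>0$ from which no controlled solution obeying (i) reaches $\mathcal T$ before time $c/\log(1/d_0)$.*

An explicit preliminary pulse moves any state into $\mathcal O$. This gives the following consequence.

**Corollary 3.** *Assume (2). If $\psi^0,\psi^f\in\mathcal S$ have $H$ norm at most $R$, and $T\ge\exp(CR^6)$, then a real control with $\|u\|_{L^2(0,T)}\le CR^3$ steers (1) from $\psi^0$ to $\psi^f$ in time $T$.*

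Under (2), Beauchard and Laurent [BL] proved local exact controllability. The global results that I know of [Ne, MN, D] use additional genericity or non-resonance assumptions.

I do not claim that the basin in problem (I), or the time bounds for large data, are optimal.

### 1.4 Method

The proof has two main ingredients.

The first is an observability inequality for a nonlinear output, valid for data of any size (Section 3). In projective coordinates, the resonant interactions form a strictly triangular Hilbert–Schmidt system. They can therefore be inverted with no smallness or non-resonance assumption.

The second is a family of Lyapunov functions, starting at the conserved norm, whose members dissipate the boundary traces pointwise in time (Section 4). This allows the gain to depend on the state although the feedback is unbounded.

I also use several known ideas:

- damping feedback [JQ];
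- weighted Gramians [Kom, U, Ng];
- Korobov's implicitly defined Lyapunov function [Kor];
- the smoothing effect of [BL];
- increasing the decay rate to reach the target in finite time [CN];
- Cauchy matrices for quantitative bounds [GHMXZ].

## 2. Coordinates, traces and local existence

### 2.1 Sequence spaces

Let $J=\{k\in\mathbb Z:|k|\ge2\}$ in problem (II), and add the index $1$ in problem (I). Set $\omega_{-k}=-\omega_k$ for $k\geq2$. Considering equal and opposite signs separately gives
$$|\omega_j-\omega_k|\ge|j-k|\,(|j|+|k|)\ge(j-k)^2\qquad(j,k\in J).\tag{4}$$

Call a sequence on $J$ *symmetric* if $z_{-k}=\bar z_k$ for $k\ge2$ and, in problem (I), $z_1$ is real. Let $X$ be the real Hilbert space of symmetric $\ell^2$ sequences, with $(z,y)=\sum z_k\bar y_k$ and norm $\|\cdot\|$. Let $A=\operatorname{diag}(-i\omega_k)$, and let $\Pi_n$ be truncation to $|k|\le n$.

Split $\{|k|\ge2\}$ into four classes $J_1,\dots,J_4$ according to sign and parity, with indicator sequences $\mathbf 1_\nu$. Let $Y$ be the space of symmetric sequences of the form
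$$y=y^\circ+\sum_{\nu=1}^4y^\nu\mathbf 1_\nu,\qquad y^\circ\in X,\qquad\text{with }\ \|y\|_Y=\|y^\circ\|+\Big(\sum_\nu|y^\nu|^2\Big)^{1/2}.$$
Then $X\subset Y\subset\ell^\infty$, and the constant sequence $\mathbf 1$ belongs to $Y$. For $z\in X$, $\tau\in\mathbb C^4$ and $y\in Y$, set
$$[z,\tau;y]=(z,y^\circ)+\operatorname{Re}\sum_\nu\tau_\nu\overline{y^\nu},\qquad\text{so that}\quad |[z,\tau;y]|\le(\|z\|+|\tau|)\|y\|_Y.$$

For finitely supported $z$, define its *trace* $\tau z\in\mathbb C^4$ by $\tau_\nu z=\sum_{k\in J_\nu}z_k$. Whenever $\tau z$ is defined, we write $[z,y]=[z,\tau z;y]$. For finitely supported $z$, this is simply $\sum z_k\bar y_k$.

### 2.2 Projective coordinates

For $\psi\in\mathcal O$, define $z\in X$ by
$$z_k=\frac{\psi_k}{ib_k\psi_1}\quad(k\ge2),\qquad\text{and in problem (I),}\quad z_1=\frac2{b_1}\tan\frac{\arg\psi_1}2 .$$
Put
$$w(z)=\varphi_1+i\sum_{k\ge2}b_kz_k\varphi_k,\qquad m(z)=\langle\mu w(z),\varphi_1\rangle=b_1+i\sum_{k\ge2}b_k^2z_k .$$
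Then $\psi=\psi_1w(z)$. Along an $\mathcal O$-valued solution we have $\dot\psi_1=ium(z)\psi_1$, and hence
$$\dot z=Az+u\,g(z)\tag{5}$$
coordinatewise. Here $g(z)$ is the symmetric sequence with
$$g_k=\frac{\langle\mu w(z),\varphi_k\rangle}{b_k}-im(z)z_k\quad(k\ge2),\qquad g_1=\Big(1+\frac{b_1^2z_1^2}4\Big)\frac{\operatorname{Re}m(z)}{b_1}.$$

Conversely, let $z$ be a continuous $X$-valued solution of (5) that starts at the coordinates of $\psi^0$. Then
$$\psi(t)=\psi_1^0\exp\Big(i\int_0^tu\,m(z)\,ds\Big)\,w(z(t))\tag{6}$$
solves (1), stays in $\mathcal O$, and has coordinates $z(t)$. For problem (I), note that $2\arctan(b_1z_1/2)$ and a continuous argument of $\psi_1$ both have derivative $u\operatorname{Re}m$.

For $w\in H$, three integrations by parts give
$$k^3\langle\mu w,\varphi_k\rangle=\frac{\sqrt2}{\pi^3}\Big((-1)^k(\mu w)''(1)-(\mu w)''(0)-\int_0^1(\mu w)'''\cos(k\pi x)\,dx\Big).$$
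This is a 2-periodic sequence plus an $\ell^2$ sequence, both of size at most $C\|w\|_H$. In particular, for $k\geq 2$ in $J_\nu$,
$$k^3b_k=\beta_\nu+r_k,\qquad (r_k)\in\ell^2,\tag{7}$$
and $\beta_\nu\ne0$ by (2). Therefore $1/(k^3b_k)$ is also 2-periodic plus $\ell^2$.

It follows that $c\,d(\psi)\le\|z\|\le C\,d(\psi)$. It also follows that $g:X\to Y$ is a continuous polynomial map of degree at most three, with $g(0)=\mathbf 1$. On a ball of radius $R\ge1$, both $\|g\|_Y$ and the Lipschitz constant of $g$ are at most $CR^3$.

### 2.3 Traces and local existence

**Lemma 4.** *Let $T\le1$, $z^0\in X$ and $f\in L^2(0,T;Y)$. The coordinatewise solution of $\dot z=Az+f$, $z(0)=z^0$, belongs to $C([0,T];X)$. The limit $\tau z:=\lim_n\tau\Pi_nz$ exists in $L^2(0,T)$, and*
$$\sup_t\|z(t)-e^{tA}z^0\|\le CT^{1/4}\|f\|_{L^2Y},\qquad \|\tau z\|_{L^2}\le CT^{1/4}\big(\|z^0\|+\|f\|_{L^2Y}\big).$$

*Proof.* By (4), $\big|\int_0^Te^{i(\omega_j-\omega_k)t}dt\big|\le\min(T,2(j-k)^{-2})$. Also $\sum_{n\in\mathbb Z}\min(T,2n^{-2})\le C\sqrt T$. Schur's test and duality give
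$$\Big\|\sum_k y_ke^{-i\omega_kt}\Big\|_{L^2(0,T)}\le CT^{1/4}\|y\|,\qquad \Big\|\Big(\int_0^Tv(s)e^{i\omega_ks}ds\Big)_k\Big\|\le CT^{1/4}\|v\|_{L^2}.\tag{8}$$

The first inequality, together with Minkowski's inequality, handles $z^0$ and the $X$-valued part of $f$. Applied to tails, it also gives convergence of the corresponding traces.

It remains to treat $f=v(t)\mathbf 1_\nu$. The second inequality in (8), applied to restrictions of $v$ to subintervals, gives continuity in $\ell^2$ and the first bound. Extend $v$ by zero. The function $e^{-t/T}\tau_\nu\Pi_nz$ is obtained from $e^{-t/T}v$ by the Fourier multiplier
$$\sum_{k\in J_\nu,\ |k|\le n}\frac1{T^{-1}+i(\xi+\omega_k)} .$$
Choose $k_0$ minimizing $|\xi+\omega_{k_0}|$. Then $|\xi+\omega_k|\ge(k-k_0)^2/2$ by (4). So the sum of the absolute values of the terms is at most $C\sqrt T$, uniformly in $\xi$ and $n$. Plancherel's theorem and dominated convergence finish the proof. ∎

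Lemma 4 applies to every solution of (5), with $f=ug(z)$. For the two positive classes, (7) gives
$$\sum_{k\in J_\nu}k^3\psi_k=i\psi_1\Big(\beta_\nu\,\tau_\nu z+\sum_{k\in J_\nu}r_kz_k\Big)\quad\text{in }L^2_{\rm loc}.$$
Hence the traces
$$\psi_{xxx}(0)=-\sqrt2\pi^3\sum_{k\geq1} k^3\psi_k,\qquad \psi_{xxx}(1)=-\sqrt2\pi^3\sum_{k\geq1}(-1)^kk^3\psi_k$$
exist. Since $\beta_\nu\psi_1\neq0$, these relations can be solved for $\tau z$. Thus every law $u=[z,h(z)]$, with $h$ locally Lipschitz and $Y$-valued, has the form (3) with locally Lipschitz coefficients.

An *annulus* is a set $\{z\in X:r\le\|z\|\le R\}$ with $r>0$.

**Lemma 5.** *Let $h:X\setminus\{0\}\to Y$ be bounded and Lipschitz on every annulus. For $z^0$ in an annulus, equation (5) with $u=[z,h(z)]$ has a unique solution on a time interval that depends only on $h$ and the annulus. The pair $(z,u)\in C([0,T];X)\times L^2(0,T)$ depends continuously on $z^0$.*

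*Proof.* Consider the pairs $(z,\tau)\in C([0,T];X)\times L^2(0,T;\mathbb C^4)$ with
$$\sup_t\|z(t)-e^{tA}z^0\|+\|\tau\|_{L^2}\le r/2 .$$
On this complete metric space, $f=[z,\tau;h(z)]\,g(z)$ is bounded and Lipschitz with values in $L^2(0,T;Y)$, uniformly for $T\le1$. Map $(z,\tau)$ to the solution and trace given by Lemma 4 with this $f$. For small $T$, the factor $T^{1/4}$ makes this a contraction of the space into itself.

Every solution lies in such a space on a short interval, which gives uniqueness. The same estimates applied to a difference of solutions give continuous dependence. ∎

## 3. Observability for large data

Let $T_0=2/\pi$, which is a period of $e^{tA}$. Along a solution of (5), put $G_0=[z,g(z)]$.

**Proposition 6.** *Let $R\ge1$. Every solution of (5) on $[0,T_0]$ with $\sup_t\|z(t)\|\le R$ satisfies*
$$\|z(0)\|^2\le e^{CR^2}\int_0^{T_0}\big(G_0^2+u^2\big)\,dt .$$

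*Proof.* **Step 1: a formula for $G_0$.** Suppose that $z$ is finitely supported. Put
$$\mu_{pq}=\langle\mu\varphi_p,\varphi_q\rangle,\qquad \rho=\sum_{k\ge2}|z_k|^2,\qquad \zeta=z_1\big(1+b_1^2z_1^2/4\big),$$
with $z_1=\zeta=0$ in problem (II). Substituting the definition of $g$ into $G_0=z_1g_1+2\operatorname{Re}\sum_{k\ge2}\bar z_kg_k$ gives
$$G_0=\zeta+2\operatorname{Re}\sum_{k\ge2}\eta_kz_k+\sum_{p,q\ge2}\sigma_{pq}z_p\bar z_q,\tag{9}$$
where
$$\eta_k=1+b_k^2\Big(\rho+\frac{i\zeta}{2b_1}\Big),\qquad \sigma_{pq}=i\mu_{pq}\Big(\frac{b_p}{b_q}-\frac{b_q}{b_p}\Big).$$
Note that $|\eta_k|\ge1$, $|\zeta|\ge|z_1|$ and $\sigma_{pp}=0$.

For $p>q$, the identity $\varphi_1\varphi_j=\cos((j-1)\pi x)-\cos((j+1)\pi x)$ telescopes to give
$$\mu_{pq}=\sum_{l=0}^{q-1}b_{p-q+1+2l}.$$
Hence $|\mu_{pq}|\le C\min\big((p-q)^{-2},\,q(p-q)^{-3}\big)$. Also $|\sigma_{pq}|\le C(p/q)^3|\mu_{pq}|$. Using the first bound on $\mu_{pq}$ when $q\ge p/2$, and the second otherwise, we get
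$$|\sigma_{pq}|\le C\big((p-q)^{-2}+q^{-2}\big)\qquad(p>q\ge2).\tag{10}$$

**Step 2: free solutions.** Evaluate (9) along $e^{tA}z$. The quantities $\rho$, $\zeta$ and $\eta_k$ are constant in time. So $G_0$ is a $T_0$-periodic trigonometric polynomial with mean $\zeta$. For $k\ge2$, its coefficient of $e^{-i\omega_kt}$ is
$$\hat G_k=\eta_kz_k+\sum_{(p,q)\in\mathcal R_k}\sigma_{pq}z_p\bar z_q,\qquad \mathcal R_k=\{(p,q):p,q\ge2,\ p^2-q^2=k^2-1\}.$$
If $(p,q)\in\mathcal R_k$, then $p>k$, and $p$ determines $q$. Set
$$N_k=\sum_{p\ge k}|z_p|^2,\qquad \varepsilon_k=\sum_{(p,q)\in\mathcal R_k}|\sigma_{pq}|^2|z_q|^2 .$$
By Cauchy–Schwarz, $|z_k|\le|\hat G_k|+(\varepsilon_kN_{k+1})^{1/2}$. Therefore
$$N_k\le2|\hat G_k|^2+(1+2\varepsilon_k)N_{k+1}.$$
Since $N_k=0$ for large $k$, downward induction gives
$$N_2\le2\exp\Big(2\sum_k\varepsilon_k\Big)\sum_k|\hat G_k|^2 .$$

The sets $\mathcal R_k$ are disjoint. If $(p,q)\in\mathcal R_k$, then $q^2-1=p^2-k^2\ge2p-1$, so $q<p\le q^2$. By (10),
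$$\sum_k\varepsilon_k\le C\sum_{q\ge2}|z_q|^2\sum_{q<p\le q^2}\big((p-q)^{-4}+q^{-4}\big)\le C\|z\|^2 .$$
Since $\|z\|^2=z_1^2+2N_2$, Bessel's inequality yields
$$\|z\|^2\le Ce^{C\|z\|^2}\int_0^{T_0}\big[e^{tA}z,\,g(e^{tA}z)\big]^2dt.\tag{11}$$
By Lemma 4, both sides are continuous in $z\in X$. So (11) holds for all $z\in X$.

**Step 3: controlled solutions.** Let $\tilde z(t)=e^{tA}z(0)$. Lemma 4 gives
$$\sup_t\|z-\tilde z\|+\|\tau(z-\tilde z)\|_{L^2}\le CR^3\|u\|_{L^2},\qquad \|\tau\tilde z\|_{L^2}\le CR.$$
Therefore
$$[z,g(z)]-[\tilde z,g(\tilde z)]=[z-\tilde z,\,g(z)]+[\tilde z,\,g(z)-g(\tilde z)]$$
has $L^2$ norm at most $CR^7\|u\|_{L^2}$. Now apply (11) to $z(0)$. ∎

## 4. A family of Lyapunov functions

Call a matrix $K$ on $J$ *dominated* if $K_{jj}=0$ and $|K_{jk}|\le|\omega_j-\omega_k|^{-1}$ for $j\neq k$. By (4),
$$\sum_{k\ne j}|\omega_j-\omega_k|^{-1}\le|j|^{-2/3}\sum_{k\ne j}|j-k|^{-4/3}\le C|j|^{-2/3},$$
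which is square summable in $j$. So there is an absolute constant $D$ such that every dominated $K$ satisfies
$$\|K\|_{\ell^\infty\to\ell^2}\le D,\qquad K\Pi_n\to K\ \text{ and }\ \Pi_nK\Pi_n\to K\ \text{ in }\mathcal L(\ell^\infty,\ell^2).\tag{12}$$
By dominated convergence, these limits are uniform in $K$. All matrices introduced below preserve symmetric sequences.

### 4.1 The normalized Gramian

For $\gamma\ge0$, let $K_\gamma$ be the dominated matrix with off-diagonal entries $(\gamma-i(\omega_j-\omega_k))^{-1}$. Set $\Gamma_\gamma=I+\gamma K_\gamma$. This matrix is Hermitian, and $\Gamma_0=I$. For $\gamma>0$ and finitely supported $y$,
$$(\Gamma_\gamma y,y)=\gamma\int_0^\infty e^{-\gamma t}|E_y(t)|^2dt,\qquad E_y(t):=\sum_ky_ke^{-i\omega_kt}.\tag{13}$$
The first $\gamma$-derivative of $\gamma K_\gamma$ is dominated, and so is half of the second. Hence $\gamma\mapsto\Gamma_\gamma-I$ is $C^1$ from $[0,\infty)$ to $\mathcal L(\ell^\infty,\ell^2)$.

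**Lemma 7.** *The operator $\Gamma_\gamma$ is positive and invertible on $\ell^2$. Let $P_\gamma=\Gamma_\gamma^{-1}$ and $W_\gamma(z)=(P_\gamma z,z)$. Extend $P_\gamma$ to $\ell^\infty$ by $P_\gamma y=y-\gamma P_\gamma K_\gamma y$. Then:*

*(a) $\|\Gamma_\gamma\|_{\mathcal L(\ell^2)}+\|P_\gamma\|_{\mathcal L(\ell^2)}\le e^{C\sqrt{1+\gamma}}$.*

*(b) $|\partial_\gamma W_\gamma(z)|\le C(1+\gamma)^{-1/2}W_\gamma(z)$.*

*(c) For finitely supported $z\in X$, $\ 2(P_\gamma Az,z)=\gamma\big(-W_\gamma(z)+[z,P_\gamma\mathbf 1]^2\big)$.*

*Proof.* (a) By (12), $\|\Gamma_\gamma\|\le1+D\gamma$. For $\gamma>0$, a finite principal section of $\Gamma_\gamma/\gamma$ is a Cauchy matrix $Q=\big(1/(x_j+y_k)\big)$, with $x_j=\gamma-i\omega_j$ and $y_k=i\omega_k$. The classical inversion formula [Sch] reads $Q^{-1}=\Delta_1Q^{\mathsf T}\Delta_2$, where $\Delta_1,\Delta_2$ are diagonal and
$$(\Delta_1)_{kk}=\frac{\prod_l(x_l+y_k)}{\prod_{l\ne k}(y_k-y_l)},\qquad (\Delta_2)_{jj}=\frac{\prod_l(x_j+y_l)}{\prod_{l\ne j}(x_j-x_l)} .$$
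By (4) and the product formula for $\sinh$, these entries have modulus at most
$$\gamma\prod_{n\ge1}(1+\gamma/n^2)^2\le\gamma e^{2\pi\sqrt\gamma}.$$
So every finite section of $\Gamma_\gamma$ has an inverse of norm at most $e^{4\pi\sqrt\gamma}(1+D\gamma)$. The sections are nonnegative by (13). This gives a lower bound on the quadratic form of $\Gamma_\gamma$ and proves (a).

(b) We have $\partial_\gamma W_\gamma(z)=-(\Gamma_\gamma'y,y)$ and $W_\gamma(z)=(\Gamma_\gamma y,y)$, with $y=P_\gamma z$. By density, it suffices to prove
$$|\partial_\gamma\log(\Gamma_\gamma y,y)|\le C(1+\gamma)^{-1/2}$$
for fixed, finitely supported $y\ne0$. For $\gamma\le1$, this follows from (a) and $\|\Gamma'_\gamma\|\le D$.

For $\gamma\ge1$, (13) shows that the logarithmic derivative equals $1/\gamma-\bar t$. Here $\bar t\geq0$ is the mean of the probability measure on $(0,\infty)$ proportional to $e^{-\gamma t}|E_y(t)|^2dt$. By Jensen's inequality and (a),
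$$e^{\gamma\bar t/2}\le\frac{2(\Gamma_{\gamma/2}y,y)}{(\Gamma_\gamma y,y)}\le e^{C\sqrt\gamma}.$$
Thus $\bar t\le C/\sqrt\gamma$.

(c) Each finite section satisfies $A\Gamma-\Gamma A+\gamma\Gamma=\gamma\mathbf 1\mathbf 1^*$. Multiply on both sides by its inverse. With $P^n=(I+\gamma\Pi_nK_\gamma\Pi_n)^{-1}$, we get
$$\big(\gamma+i(\omega_j-\omega_k)\big)P^n_{jk}=\gamma\,(P^n\mathbf 1)_j\,\overline{(P^n\mathbf 1)_k}\qquad(|j|,|k|\le n).$$
By (12), $P^n\to P_\gamma$ in $\mathcal L(\ell^2)$, and $P^n\mathbf 1-\mathbf 1\to P_\gamma\mathbf 1-\mathbf 1$ in $\ell^2$. Pass to the limit, multiply by $z_k\bar z_j$, and sum. ∎

### 4.2 A correction that dissipates the traces

Let $M_{jk}=i/(\omega_j-\omega_k)$ when $j\ne k$ lie in the same class $J_\nu$, and let $M_{jk}=0$ otherwise. This matrix is Hermitian and dominated. It is a Fourier analogue of the Rellich multiplier: for finitely supported $z\in X$,
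$$2(MAz,z)=\sum_{j,k}i(\omega_j-\omega_k)M_{jk}z_k\bar z_j=-|\tau z|^2+\sum_{|k|\ge2}|z_k|^2.\tag{14}$$

By Lemma 7(a) and (12), we can fix $a\ge5$, depending only on $\mu$, such that $B=B_\gamma:=e^{a\sqrt{1+\gamma}}$ satisfies the following for all $\gamma\geq0$:
$$B^{-1}\|z\|^2\le W_\gamma(z)\le B\|z\|^2,\qquad \|P_\gamma\|_{\mathcal L(Y)}\le B,\qquad \gamma D\le B,$$
$$\|g(z)\|_Y\le B\quad\text{and}\quad\|g(z)-\mathbf 1\|_Y\le B\|z\|\qquad\text{when }\|z\|\le1 .$$
Define
$$L_\gamma=P_\gamma+\gamma B^{-4}M,\qquad U_\gamma(z)=(L_\gamma z,z),\qquad G_\gamma(z,\tau)=[z,\tau;L_\gamma g(z)].$$
Then $L_0=I$, so $G_0$ agrees with Section 3. The map $\gamma\mapsto L_\gamma-I$ is $C^1$ with values in $\mathcal L(\ell^\infty,\ell^2)$. Moreover,
$$|U_\gamma-W_\gamma|\le B^{-2}W_\gamma,\qquad B^{-2}\|z\|^2\le U_\gamma(z)\le B^2\|z\|^2.\tag{15}$$

The $\gamma$-derivative of the correction $\gamma B^{-4}(Mz,z)$ has modulus at most $C\sqrt{1+\gamma}\,B^{-3}W_\gamma$. Together with Lemma 7(b), this gives a constant $a'$ such that
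$$|\partial_\gamma U_\gamma|\le a'(1+\gamma)^{-1/2}U_\gamma.\tag{16}$$

By Lemma 7(c) and (14), finitely supported $z$ satisfy $2(L_\gamma Az,z)=\mathcal D_\gamma(z,\tau z)$, where
$$\mathcal D_\gamma(z,\tau):=\gamma\Big(-W_\gamma(z)+[z,\tau;P_\gamma\mathbf 1]^2-B^{-4}|\tau|^2+B^{-4}\sum_{|k|\ge2}|z_k|^2\Big).$$

**Lemma 8.** *Let $z\in X$ and $\tau\in\mathbb C^4$. If $\gamma=0$, or if $\|z\|\le B_\gamma^{-5}$, then*
$$\mathcal D_\gamma(z,\tau)\le-\tfrac\gamma2\,U_\gamma(z)+2\gamma\,G_\gamma(z,\tau)^2 .$$

*Proof.* For $\gamma=0$, both sides vanish. Otherwise put $\kappa=[z,\tau;P_\gamma\mathbf 1]$. Then
$$G_\gamma-\kappa=[z,\tau;P_\gamma(g(z)-\mathbf 1)]+\gamma B^{-4}(z,Mg(z)),$$
and so
$$|G_\gamma-\kappa|\le B^2\|z\|(\|z\|+|\tau|)+B^{-2}\|z\|\le B^{-3}|\tau|+2B^{-2}\|z\| .$$
Hence $\kappa^2\le2G_\gamma^2+4B^{-6}|\tau|^2+16B^{-4}\|z\|^2$. Since $B\ge100$, the term $-B^{-4}|\tau|^2$ in $\mathcal D_\gamma$ absorbs the trace term. We obtain
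$$\mathcal D_\gamma\le\gamma\big(-W_\gamma+17B^{-3}W_\gamma+2G_\gamma^2\big).$$
Now use (15). ∎

## 5. Proof of Theorem 1

### Step 1: the feedback

Set $s_0=6a$ and $\delta=\min\big(1/(10a),\,1/(2a')\big)$.

If $\lambda=\infty$, let $\chi(r)=r$. If $\lambda<\infty$, choose a smooth $\chi$ with $0\le\chi'\le1$, equal to $r$ for $r\le\sqrt{6\lambda}$ and constant for $r\ge\sqrt{7\lambda}$. Define
$$\gamma(s)=\chi\big(\delta(s-s_0)_+\big)^2 .$$
This function is $C^1$ and nondecreasing, with $\gamma'\le2\delta\sqrt\gamma$ and $\sqrt{\gamma(s)}\le\delta(s-s_0)_+$.

For $z\ne0$, put $\Phi(s,z)=2s+\log U_{\gamma(s)}(z)$. By (16),
$$1\le\partial_s\Phi\le3 .$$
So there is a unique number $S=S(z)$ such that
$$U_{\gamma(S)}(z)=e^{-2S}.$$
By the implicit function theorem, $S$ is $C^1$ on $X\setminus\{0\}$, with $\nabla S=-2L_\gamma z/(U_\gamma\,\partial_s\Phi)$. From now on, $\gamma$ means $\gamma(S(z))$. By (15),
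$$\big|S+\log\|z\|\big|\le\log B_\gamma=a\sqrt{1+\gamma}\le a+\tfrac1{10}(S-s_0)_+.\tag{17}$$

There are two regimes.

- If $S\le s_0$, then $\gamma=0$ and $\|z\|=e^{-S}$.
- If $S\ge s_0$, then $6\log B_\gamma\le S$, so $\|z\|\le B_\gamma e^{-S}\le B_\gamma^{-5}$.

Thus Lemma 8 applies at every $z\ne0$. Define the feedback by
$$\boxed{\,u=-(1+\gamma)\,[z,\,L_\gamma g(z)],\qquad \gamma=\gamma(S(z)),\,}\tag{18}$$
with $u=0$ at $z=0$.

By (17), $S$ and $\nabla S$ are bounded on every annulus. Hence $h(z)=-(1+\gamma)L_\gamma g(z)$ satisfies the hypothesis of Lemma 5. If $\lambda<\infty$, then $\gamma$ is constant near $z=0$, so $h$ is Lipschitz there too.

By Section 2.3, (18) has the form (3) with the stated regularity. In problem (II) it is phase-invariant, because $z$ is. By Section 2.2, it suffices to prove the remaining assertions for $z$.

### Step 2: a differential inequality

We claim that along a closed-loop solution, on any compact interval where $z\ne0$, the function $S(t)=S(z(t))$ is absolutely continuous and
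$$\dot S\ge\frac\gamma6+\frac23\,e^{2S}G_\gamma^2.\tag{19}$$

Let $z^n=\Pi_nz$. Then $z^n\to z$ uniformly and $\tau z^n\to\tau z$ in $L^2$. Also $\dot z^n=Az^n+u\Pi_ng(z)$. For large $n$, the finite-dimensional chain rule gives, with $\gamma_n=\gamma(S(z^n))$,
$$\frac d{dt}S(z^n)=-\frac{\mathcal D_{\gamma_n}(z^n,\tau z^n)+2u\,\big(z^n,L_{\gamma_n}\Pi_ng(z)\big)}{U_{\gamma_n}(z^n)\,\partial_s\Phi(S(z^n),z^n)} .$$

The denominator converges uniformly to a positive continuous function. The term $\mathcal D_{\gamma_n}(z^n,\tau z^n)$ converges in $L^1$. Since $L_\gamma-I=-\gamma P_\gamma K_\gamma+\gamma B^{-4}M$, (12) shows that
$$\big(z^n,L_{\gamma_n}\Pi_ng(z)\big)=[z^n,g(z)]+\big(z^n,(L_{\gamma_n}-I)\Pi_ng(z)\big)\longrightarrow G_\gamma\quad\text{in }L^2 .$$
So the derivatives converge in $L^1$, and $S(t)$ is absolutely continuous. By (18) and Lemma 8,
$$\dot S=\frac{-\mathcal D_\gamma+2(1+\gamma)G_\gamma^2}{U_\gamma\,\partial_s\Phi}\ge\frac{\frac\gamma2U_\gamma+2G_\gamma^2}{3U_\gamma}.$$
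This is (19).

### Step 3: global existence and stability

Let $z^0\ne0$ and $R=\max(1,\|z^0\|)$. Let $[0,T_*)$ be the maximal interval of existence in $X\setminus\{0\}$. Since $S$ is nondecreasing, the two regimes of Step 1 give
$$\|z(t)\|\le R,\qquad S(t)\ge-\log R.\tag{20}$$
By (18) and (19),
$$\int_0^{T_*}u^2\,dt\le\frac32\int_{S(0)}^\infty(1+\gamma(s))^2e^{-2s}\,ds,\tag{21}$$
and $\gamma(s)\le s_+^2$.

If $S(0)\le0$, then (20) and (21) give $\sup\|z\|+\|u\|_{L^2}\le C\|z^0\|$.

If $S(0)\ge0$, then $\|z^0\|\le1$, and (17) gives $S(0)\ge\frac{10}{11}\big(\log(1/\|z^0\|)-a\big)$. In this case (17) and (21) yield
$$\sup\|z\|+\|u\|_{L^2}\le Ce^{-9S(0)/10}\le C\|z^0\|^{9/11}\le C\|z^0\|^{3/4}.$$

If $T_*<\infty$, Lemma 5 shows that $z$ leaves every annulus. By (17), (20) and monotonicity, $S(t)\to\infty$ and $z(t)\to0$ as $t\to T_*$. Since $u\in L^2(0,T_*)$, extending $z$ and $u$ by zero gives a global closed-loop solution.

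No solution can leave $0$. Indeed, on an interval where $z\neq0$ whose left endpoint is a zero of $z$, the nondecreasing function $S$ would tend to $+\infty$ at that left endpoint. This proves global existence, uniqueness and (i).

Lemma 5 gives continuous dependence of $(z,u)$ on compact subintervals of $[0,T_*)$. Applying (i) from a time just before $T_*$ extends this to all bounded intervals. At $z^0=0$, continuity follows from (i) directly. Formula (6) then gives continuous dependence of $\psi$.

### Step 4: reaching gain one

Let $s_1=s_0+1/\delta$, so that $\gamma(s_1)=1$. Suppose that $S\le s_1$ on $[t,t+T_0]\subset[0,T_*)$. On this interval, $\|z\|\ge c$ by (17), and $|u|\le2|G_\gamma|$. Since $\gamma>0$ forces $\|z\|\le1$, we also have
$$|G_\gamma-G_0|=\big|\big(z,(L_\gamma-I)g(z)\big)\big|\le C\gamma\le C\sqrt\gamma .$$
Proposition 6, (19) and (20) now give
$$c\le e^{CR^2}\int_t^{t+T_0}\big(G_\gamma^2+\gamma\big)\,ds\le 6R^2e^{CR^2}\big(S(t+T_0)-S(t)\big).$$
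So, until it reaches $s_1$, the function $S$ increases by at least $e^{-CR^2}$ in each period. Since $S(0)\ge-\log R$, there is a time $t_1\le e^{CR^2}$ with $S(t_1)\ge s_1$. These constants do not depend on $\lambda$.

### Step 5: conclusion

For $t_1\le t<T_*$, as long as $\gamma<6\lambda$, we have $\gamma=\delta^2(S-s_0)^2$. Then (19) gives
$$\frac d{dt}\,\frac1{S-s_0}\le-\frac{\delta^2}6 .$$
This stage must therefore end by the time
$$t_2=t_1+\frac6{\delta^2\,(S(t_1)-s_0)} .$$

In general, $t_2\le e^{CR^2}$. If $\|z^0\|$ is small enough, (17) lets us take $t_1=0$ and gives $S(0)-s_0\ge\frac12\log(1/\|z^0\|)$. Since $\|z^0\|$ is comparable to $d_0$, we obtain $t_2\le\Theta(d_0)$ in all cases.

If $\lambda=\infty$, this shows that $T_*\le\Theta(d_0)$, which is (iii).

If $\lambda<\infty$, then $\gamma\ge6\lambda$, and hence $\dot S\ge\lambda$, for $\Theta(d_0)\le t<T_*$. Thus $S(t)\ge S(0)+\lambda(t-\Theta(d_0))_+$ on $[0,T_*)$. Since $\gamma\le7\lambda$, (17) gives
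$$\|z(t)\|\le e^{2a\sqrt{1+7\lambda}}\,e^{-\lambda(t-\Theta(d_0))_+}\,\|z^0\| .$$
This is (ii). ∎

## 6. Optimality and global controllability

**Proof of Proposition 2(a).** Suppose that $\mathcal B$ contains a state $\xi$ orthogonal to $\varphi_1$. Then it contains the whole unit sphere $\Sigma\cong S^3$ of $\operatorname{span}_{\mathbb C}\{\varphi_1,\xi\}$. For large $t$, the map $\psi\mapsto\langle\phi_t(\psi),\varphi_1\rangle$ from $\Sigma$ to $\mathbb C$ is continuous, odd and nowhere zero. This contradicts the Borsuk–Ulam theorem. ∎

**Proof of Proposition 2(b).** Let $\varepsilon>0$ be small and $n=\lceil\log(1/\varepsilon)\rceil$. Choose a unit vector $y\in X$, supported in $2\le|k|\le n+2$, such that $\sum_{k\ge2}y_k\omega_k^j=0$ for $0\le j<n$. This is possible because there are $n$ linear conditions on $n+1$ complex unknowns. By Taylor's formula,
$$|E_y(t)|\le\|y\|_{\ell^1}\frac{(\omega_{n+2}t)^n}{n!}\le(C_1nt)^n$$
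for an absolute constant $C_1\ge1$.

Take $z(0)=\varepsilon y$, so that $d_0$ is comparable to $\varepsilon$. Suppose that (i) holds and that $z(T)=0$ for some $T\le1/(eC_1n)$. Then $|E_y|\le\varepsilon$ on $[0,T]$. Integrate the identity
$$\frac d{dt}\big(z,e^{tA}y\big)=uE_y+u\,\big[e^{tA}y,\,g(z)-\mathbf 1\big]$$
over $[0,T]$. By (8) and (i),
$$\varepsilon\le\|u\|_{L^2}\big(\varepsilon+C\sup_t\|z(t)\|\big)\le C\varepsilon^{3/2}.$$
This is false for small $\varepsilon$. ∎

**Proof of Corollary 3.** We use the well-posedness result of [BL, Proposition 2]. For $\psi^0\in H$ and $u\in L^2(0,T_0)$, equation (1) has a unique solution in $C([0,T_0];H)$. It satisfies $\sup_t\|\psi(t)\|_H\le C'\|\psi^0\|_H$, where $C'$ depends only on $\mu$ and on a bound for $\|u\|_{L^2}$.

On $[0,T_0]$, apply the pulse
$$u=\pm\frac v{2\|\mu\|_\infty^2},\qquad v(t)=\operatorname{Re}\sum_{k\ge1}b_k\psi_k^0e^{-i\omega_kt},$$
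with the sign chosen so that $\pm\operatorname{Im}\psi^0_1\ge0$. Since $|v|\le\|\mu\|_\infty$, we have $\|\psi(T_0)\|_H\le CR$.

Next, $\frac d{dt}\operatorname{Im}\psi_1=u\operatorname{Re}\langle\mu\psi,\varphi_1\rangle$. By Duhamel's formula in $L^2$,
$$\big|\operatorname{Re}\langle\mu\psi(t),\varphi_1\rangle-v(t)\big|\le\|\mu\|_\infty^2\|u\|_{L^1}.$$
Using $T_0<1$, then Parseval's identity with (2), and finally Cauchy–Schwarz, we get
$$|\operatorname{Im}\psi_1(T_0)|\ge|\operatorname{Im}\psi_1^0|+\frac{\|v\|_{L^2}^2}{4\|\mu\|_\infty^2}\ge c\sum_{k\geq1}k^{-6}|\psi_k^0|^2\ge\frac c{R^2}.$$

Hence $\psi(T_0)$ lies in the set $\mathcal O$ of problem (I), with $d(\psi(T_0))\le CR^3$. By Theorem 1, the feedback $F_\infty$ brings this state to $\varphi_1$ within time $\exp(CR^6)$, with a control of $L^2$ norm at most $CR^3$.

Do the same starting from $\overline{\psi^f}$. Equation (1) is invariant under $(\psi(t),u(t))\mapsto(\overline{\psi(-t)},u(-t))$, so this gives a trajectory from $\varphi_1$ to $\psi^f$. Join the two trajectories, waiting at the equilibrium $\varphi_1$ for as long as needed. ∎
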